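\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks]{hyperref}
\usepackage[top=25truemm,bottom=25truemm,left=30truemm,right=30truemm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frkg}{\mathfrak{g}}
\newcommand{\frkm}{\mathfrak{m}}
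\newcommand{\frkt}{\mathfrak{t}}
\newcommand{\MB}{\mathcal{M}_{\mathrm{B}}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Sto}{\operatorname{\mathbb{S}to}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}

\title[Birational dynamics on wild character varieties]{The nonlinear Stokes phenomenon and birational dynamics on wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the isomonodromy equations of Jimbo, Miwa and Ueno, for any complex reductive group and any pole orders, at the irregular singularity reached by scaling the irregular types to infinity. When the critical values are real, or nearly so, we show that the equations have a Borel summable normalization, and that the nonlinear Stokes maps and exponential tori are Poisson birational transformations of the wild character variety. In semisimple rank one no reality condition is needed. This extends to every rank the rationality of the wild dynamics, conjectured by Ramis for the Painlev\'e equations and proved by Klime\v{s} for Painlev\'e~V.
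\end{abstract}

\maketitle

\section{Introduction}

This article is about the dynamics that an isomonodromy equation induces on its wild character variety. For Painlev\'e VI this dynamics is a braid group action. When the equation has an irregular singular point, much of it is carried by nonlinear Stokes maps and exponential tori. These are defined by summing divergent series, and are a priori only local analytic transformations. Ramis conjectured that for the Painlev\'e equations they are nevertheless symplectic birational maps of the wild character variety; see \cite[\S5.5]{PR24}. Our aim is to prove such a statement in arbitrary rank.

Let us state the results. Let $G$ be a connected complex reductive group with maximal torus $T$ and root system $\Phi$. Let $Q$ be a $\frkt$-valued rational function on $\bbP^1$ with poles $b_1=\infty,b_2,\dots,b_m$, of orders $r_i\geq1$ and with regular leading coefficients. Let $a_1,\dots,a_s$ be further points, $s\geq 0$. We consider connections with irregular type $tQ$ at the $b_i$ and simple poles at the $a_k$. Their monodromy data, framed at $\infty$, form a variety $\calR$, and $\MB=\calR/T$ is the wild character variety. Keeping the monodromy data $\RH_t$ constant as $t$ varies gives the \emph{isomonodromy equation}. It is the restriction of the Jimbo--Miwa--Ueno system \cite{JMU} to a line in the space of times, and we study it at $t=\infty$. Painlev\'e V is the case $G=\mathrm{SL}_2$, $m=r_1=1$, $s=2$.

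Put $q_\alpha=\alpha\circ Q$. We assume throughout the generic condition that the critical points of each $q_\alpha$ in $\bbP^1\setminus\{b_i\}$ are non-degenerate and different from the $a_k$. Let $S$ consist of these critical points and the $a_k$. In Section~\ref{sec:normal} we attach a space of model connections to each $p\in S$. The product of these spaces and $\frkt^{m-1}$ is a vector space $\calP$, which provides coordinates for the isomonodromy equation and carries the \emph{normal form}
\begin{equation}\label{eq:normal}
 \frac{dX_p}{dt}=\Bigl[Q(p)-\frac{\Lambda_p(X_p)}{k_pt},\,X_p\Bigr],\qquad \frac{d\Lambda_i}{dt}=0 .
\end{equation}
Here $k_p\in\{1,2\}$ and $\Lambda_p$ is a $\frkt$-valued polynomial. The normal form has elementary first integrals $c_t\colon\calP\to\calP$, and the \emph{exponential torus} $\bbT=T^S$ acts on it by symmetries. Taking the Stokes data of the models gives a $\bbT$-equivariant holomorphic map $\nu\colon\calP\to\calB$ to an algebraic variety. Finally, put $\frkt_\R=\{\xi\in\frkt\mid\alpha(\xi)\in\R\text{ for all }\alpha\in\Phi\}$ and
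\[
 \Theta=\pi\Z\cup\{\,\theta\in\R\mid e^{\ii\theta}(q_\alpha(p)-q_\alpha(p'))\in\R^\times\text{ for some }\alpha\in\Phi,\ p,p'\in S\,\}.
\]

\begin{theorem}\label{thm:main}
Suppose that either
\begin{enumerate}
 \item[(a)] $Q(p)\in\frkt_\R$ for all $p\in S$, so that $\Theta=\pi\Z$; or
 \item[(b)] $G$ has semisimple rank one.
\end{enumerate}
Let $I$ range over the connected components of $\R\setminus\Theta$.
\begin{enumerate}
 \item On the sector $\arg t\in I+[-\pi/2,\pi/2]$ there is a unique transformation $H_I(t,x)=x+O(t^{-1/2})$ taking \eqref{eq:normal} to the isomonodromy equation. The $H_I$ are the Borel sums of a single formal series in $t^{-1/2}$.
 \item There is an open immersion of algebraic varieties $\Gamma_I\colon\calB\to\calR$ such that
 \[
  \RH_t\circ H_I=\Gamma_I\circ\nu\circ c_t .
 \]
 \item The nonlinear Stokes maps $H_{I'}H_I^{-1}$ and the exponential tori $H_I\bbT H_I^{-1}$ act on monodromy data by $\Gamma_{I'}\Gamma_I^{-1}$ and $\Gamma_I\bbT\Gamma_I^{-1}$. These are Poisson birational transformations of $\MB$.
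\end{enumerate}
\end{theorem}

No condition is imposed on the exponents. Case (b) covers the unramified degenerate Garnier systems. In higher rank the conclusion persists near the real locus.

\begin{theorem}\label{thm:open}
Let $0<\eps_0<\pi/2$. Suppose that $(Q^0,a^0)$ satisfies {\rm(a)} and that each critical point is critical for only one pair of roots $\pm\alpha$. Then {\rm(1)--(3)} hold for all complex $(Q,a)$ near $(Q^0,a^0)$, with $I$ ranging over the intervals $(n\pi+\eps_0,(n+1)\pi-\eps_0)$. Such $(Q^0,a^0)$ exist for all $G$, $s$ and $r_1,\dots,r_m$.
\end{theorem}

Thus every Jimbo--Miwa--Ueno system with an irregular pole has birational wild dynamics on a nonempty open set of lines in its space of times. We also obtain connection formulae for an open set of solutions (Corollary~\ref{crl:connection}). For one irregular pole of Poincar\'e rank one we compute $\Gamma_I$ explicitly, and show that the exponential torus is generated by Dehn twists of tame character varieties, transported by the unfolding maps of Hiroe and Yamakawa (Proposition~\ref{prp:dehn}). We do not treat arbitrary complex $Q$ in higher rank, where the frequencies of \eqref{eq:normal} may produce infinitely many singular directions, nor non-regular or ramified leading terms.

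We next describe earlier work. Sectorial normalizations of the Painlev\'e equations are due to Takano and Yoshida \cite{Tak,Yos}. The study of the resulting dynamics on wild character varieties was proposed by Paul and Ramis \cite{PR15}. Klime\v{s} \cite{Kli} proved its rationality for Painlev\'e V by confluence from Painlev\'e VI, using a birational map between the two character varieties, and Paul and Ramis \cite{PR24} developed this further. Hiroe and Yamakawa \cite{HY} constructed such unfolding maps for all untwisted wild character varieties. They did not consider the dynamics for which these maps were first introduced. In higher rank, Xu obtained connection formulae for a higher rank analogue of Painlev\'e VI \cite{Xu22}. Closest to our setting, he related the large time behaviour of skew-Hermitian solutions at a third order pole to a factorization of Stokes matrices \cite{Xu26}. Algebraic factorizations of a similar kind occur in Boalch's theory of multiplicative quiver varieties \cite{Boa15}.

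Our proof does not use confluence. The analytic part is a steepest descent argument in the style of \cite{DZ,FIKN}, in the $\bar\partial$ form of \cite{MM}. In higher rank the steepest descent contours cross and generate new ones, as in the spectral networks of \cite{GMN}, and we encode this by a Maurer--Cartan equation as in \cite{CLM}. The two main new points are that this process terminates (Proposition~\ref{prp:walls}), which makes $\Gamma_I$ algebraic, and a maximum principle (Proposition~\ref{prp:open}), which makes it injective.

Throughout, $(\,,)$ is a non-degenerate invariant symmetric form on $\frkg=\Lie G$. The variable $t$ lies on the universal cover of $\C^\times$, and $\tau=t^{1/2}$. The letters $c,C$ denote positive constants.

\section{Stokes data and isomonodromy}\label{sec:stokes}

In this section we collect the standard facts that we need. They are in \cite{JMU,Boa01} for $\mathrm{GL}_n$ and in \cite{Boa02,Boa07,Boa14} for general $G$.

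\subsection{Local theory}

Let $L\supset T$ be a Levi subgroup of $G$. Consider an $L$-connection near $\zeta=\infty$ with formal solution $\widehat F\zeta^\Lambda e^{P(\zeta)}$, where $\widehat F\in L[\![\zeta^{-1}]\!]$, $\Lambda\in\frkt$, $P=V\zeta^k+\cdots$ is $\frkt$-valued, and $V$ is regular for $L$. A root $\alpha$ of $L$ \emph{supports} $d\in\R$ if $\alpha(V)e^{\ii kd}<0$. List these singular directions increasingly as $d_j$, $j\in\Z$, with $d_{j+n}=d_j+2\pi$. Let $\Sto_j$ be the unipotent group generated by the root subgroups of the roots supporting $d_j$. The product of the $\Sto_j$ over a half-open arc of length $\pi/k$ maps isomorphically to a maximal unipotent subgroup of $L$, and consecutive arcs give opposite subgroups.

There is a unique \emph{canonical solution} $Y_j=F_j\zeta^\Lambda e^P$ with $F_j\sim\widehat F$ on
\begin{equation}\label{eq:super}
 d_j-\pi/2k<\arg\zeta<d_{j+1}+\pi/2k .
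\end{equation}
The Stokes factor $S_j=Y_j^{-1}Y_{j-1}$ lies in $\Sto_j$. With $h=e^{2\pi\ii\Lambda}$ we have $S_{j+n}=h^{-1}S_jh$, and the monodromy of $Y_0$ is $hS_n\cdots S_1$.

Let $N(\vartheta)\subset L$ be generated by the root subgroups with $\re(\alpha(V)e^{\ii k\vartheta})<0$. We will use the uniqueness of Stokes factors in the following form.

\begin{lemma}\label{lmm:rigid}
Let $|\kappa|<\pi/2k$. Suppose that $\varphi_j\in L$, $j\in\Z$, satisfy $\varphi_j\in\Sto_j\varphi_{j-1}\Sto_j$, and $\varphi_j\in N(\vartheta)$ for all but finitely many $\vartheta\in(d_j+\kappa,d_{j+1}+\kappa)$. Then $\varphi_j=1$ for all $j$.
\end{lemma}

\begin{proof}
Take a generic $\vartheta$ in the interval \eqref{eq:super}, and let $\vartheta\in(d_l+\kappa,d_{l+1}+\kappa)$. If $j<i\leq l$ or $l<i\leq j$, then $|\vartheta-d_i|<\pi/2k$, so $\Sto_i\subset N(\vartheta)$. Hence $\varphi_l\in N(\vartheta)$ gives $\varphi_j\in N(\vartheta)$. The interval \eqref{eq:super} is longer than $\pi/k$, and $N(\vartheta)\cap N(\vartheta+\pi/k)=\{1\}$.
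\end{proof}

\begin{remark}\label{rmk:perturb}
If $V$ is replaced by a nearby $V'$, the singular directions may split. We then keep only the canonical solutions attached to the old intervals $(d_j,d_{j+1})$, which merely regroups the Stokes factors. Their ratios still lie in the old groups $\Sto_j$. They depend holomorphically on parameters, with asymptotics uniform on any given closed subsector of \eqref{eq:super} when $V'$ is close enough to $V$. For $\kappa$ in a compact set, Lemma~\ref{lmm:rigid} remains true for such $V'$, with the same proof.
\end{remark}

\subsection{Global theory}

Use the coordinate $\zeta=z$ at $b_1$ and $\zeta=(z-b_i)^{-1}$ at the other $b_i$. Let $\calM(t)$ be the set of connections $d-A$ on the trivial $G$-bundle with the following properties. The form $A$ has at most simple poles at the $a_k$ and is holomorphic away from the $a_k$ and $b_i$. At $b_i$ there is a formal solution $\widehat F_i\zeta^{-\Lambda_i}e^{tQ}$ with $\Lambda_i\in\frkt$, and $\widehat F_1(\infty)=1$. The principal parts can be prescribed independently, except for the residue at $\infty$. Hence $\calM(t)=t\,\calM(1)$ is smooth, of dimension
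\begin{equation}\label{eq:dim}
 |\Phi|\Bigl(\sum_i(r_i+1)-2\Bigr)+s\dim G+(m-1)\dim T .
\end{equation}

A point of $\calR$ is an isomorphism class of $G$-local systems on $\bbP^1\setminus\{a_k,b_i\}$ with sectorial frames $Y_j$ at each $b_i$, related by Stokes factors and a formal monodromy as above. For $i\geq2$ the frames at $b_i$ are taken up to a common factor in $T$. The affine quotient $\MB=\calR/T$ by the change of frames at $\infty$ is Boalch's Poisson variety \cite{Boa14}. The monodromy relation can be solved uniquely for the formal monodromy at $\infty$ and two consecutive maximal unipotent factors there, provided the remaining product lies in a big Bruhat cell. It follows that $\calR$ is smooth and irreducible, of dimension \eqref{eq:dim}.

As $t$ varies the singular directions rotate and the Stokes groups do not change. The canonical solutions therefore define $\RH_t\colon\calM(t)\to\calR$, holomorphic in $(t,A)$. We use the following known properties.
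\begin{itemize}
\item $\RH_t$ is a local isomorphism where the residues at the $a_k$ are non-resonant.
\item $\RH_t$ is constant along the solutions of a holomorphic differential equation in $t$, the isomonodromy equation.
\item Fix generic $\Lambda_i$ and generic adjoint orbits for the residues. Then $\RH_t$ pulls back the symplectic form of the corresponding leaf of $\MB$ to a nonzero constant multiple of $\omega$, the sum of the Kirillov--Kostant forms of the principal parts of $A$ \cite{Boa01,Boa07}.
\end{itemize}

\section{The normal form}\label{sec:normal}

In this section we define the objects that appear in Theorem~\ref{thm:main}.

\subsection{Local models}

If $p$ is one of the $a_k$, put $k_p=1$, $L_p=G$ and $\frkm_p=\frkg$. For the other $p\in S$ put $k_p=2$ and $L_p=Z_G(Q'(p))$, and let $\frkm_p$ be the sum of the root spaces of $L_p$. We write $k=k_p$ when $p$ is fixed. Near $p$,
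\[
 Q(z)=Q(p)+Q_p^c(z)+V_p(z)(z-p)^k,
\]
where $Q^c_p=0$ if $k=1$ and $Q_p^c=Q'(p)(z-p)$ if $k=2$. Thus $Q^c_p$ is central in $\Lie L_p$, and $V_p=V_p(p)$ is regular for $L_p$. The \emph{model} at $p$ is the $L_p$-connection
\begin{equation}\label{eq:model}
 d-(kV_p\zeta^{k-1}+X\zeta^{k-2})\,d\zeta\qquad(X\in\frkm_p).
\end{equation}
It has a formal solution $(1+O(\zeta^{-1}))\zeta^{\Lambda_p(X)}e^{V_p\zeta^k}$, where $\Lambda_p$ is a $T$-invariant polynomial vanishing at $0$. Its Stokes factors $S_{p,j}(X)$ are $T$-equivariant in $X$.

We also need the local isomonodromic deformation of the model in its leading coefficient \cite{JMU,Boa02}. For $V$ near $V_p$ it gives canonical solutions
\[
 Y_j(\zeta;V,X)=F_j(\zeta;V,X)\,\zeta^{\Lambda_p(X)}e^{V\zeta^k}
\]
with the same Stokes factors $S_{p,j}(X)$. The form $dY_j\,Y_j^{-1}$ is holomorphic in $(\zeta,V)$, except for a logarithmic pole of its $d\zeta$-component at $\zeta=0$ when $k=1$.

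\subsection{Coordinates and normalizations}

Put $\calP=\prod_{p\in S}\frkm_p\times\frkt^{m-1}$, with points $x=((X_p),(\Lambda_i)_{i\geq2})$. Write $\Lambda_p=\Lambda_p(X_p)$ and define $\Lambda_1$ by $\sum_p\Lambda_p+\sum_i\Lambda_i=0$. Each $q_\alpha$ has $\sum(r_i+1)-2$ critical points outside its poles, so $\dim\calP$ equals \eqref{eq:dim}. The torus $\bbT=T^S$ acts on $\calP$ by conjugating each $X_p$. The solutions of \eqref{eq:normal} are the level sets of
\[
 c_t(x)=\bigl((\Ad(t^{\Lambda_p/k_p}e^{-tQ(p)})X_p),(\Lambda_i)\bigr).
\]

For $A\in\calM(t)$ define $x(A)\in\calP$ as follows. The $\Lambda_i$ are the exponents of $A$. If $k_p=1$, then $X_p=\res_pA$. If $k_p=2$, then $X_p$ is the $\frkm_p$-component of $\tau^{-1}(A/dz)(p)$.

\begin{lemma}
For $t=1$ the map $A\mapsto x(A)$ is a chart of $\calM(1)$ at $dQ$.
\end{lemma}

\begin{proof}
Let $\dot A$ be a tangent vector killed by the differential. Its $\frkt$-component has simple poles and no residues, so it is zero. Its $\alpha$-component has poles of order at most $r_i+1$ at $b_i$, and at most $r_1$ at $\infty$. It has no other poles and vanishes at the critical points of $q_\alpha$. So $\dot A_\alpha/dq_\alpha$ is holomorphic on $\bbP^1$ and vanishes at $\infty$. Hence $\dot A=0$, and the dimensions agree.
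\end{proof}

By scaling, $x$ is a coordinate system on the set of $A\in\calM(t)$ with $A/t$ near $dQ$. Its image contains any given compact subset of $\calP$ once $|t|$ is large. We write the isomonodromy equation in these coordinates.

\begin{definition}
A \emph{normalization} on an open interval of values of $\arg t$ is a holomorphic map $H(t,x)=x+O(\tau^{-1})$ that sends solutions of \eqref{eq:normal} to solutions of the isomonodromy equation. It is required to be defined, with this estimate, for large $|t|$, uniformly for $x$ and $\arg t$ in compact sets.
\end{definition}

\begin{lemma}\label{lmm:unique}
On an interval longer than $\pi$ there is at most one normalization.
\end{lemma}

\begin{proof}
Two normalizations differ by a symmetry $\psi=x+O(\tau^{-1})$ of \eqref{eq:normal}. No function $e^{\lambda t}$ tends to zero throughout a sector of opening greater than $\pi$. Since $\psi(t,0)$ is a solution of \eqref{eq:normal} tending to zero, it vanishes. The $1/t$ term of \eqref{eq:normal} vanishes to second order at $x=0$. So the lowest order Taylor coefficients of $\psi-x$ are constant multiples of functions $e^{\lambda t}$, and they vanish too.
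\end{proof}

\subsection{Local monodromy data}

Let $\calB_p$ be the variety of Stokes data $(h_p,(S_{p,j}))$ for the irregular type $V_p\zeta^k$ in $L_p$, with the relation $h_pS_{p,n}\cdots S_{p,1}=1$ imposed if $k=2$. In terms of opposite maximal unipotent subgroups $U^\pm$ of $L_p$, it is $U^-\times T\times U^+$ if $k=1$ and an open subset of $U^-\times U^+$ if $k=2$. Hence
\[
 \calB=\prod_{p\in S}\calB_p\times T^{m-1}
\]
is a smooth irreducible $\bbT$-variety of dimension \eqref{eq:dim}.

Let $\Sigma^\circ=\bbP^1\setminus(S\cup\{b_i\})$, with universal cover $\widetilde\Sigma$. Fix a component in $\widetilde\Sigma$ of the preimage of a punctured disc around each puncture. Fix branches of $\log(z-p)$ and $\log(z-b_i)$ on $\widetilde\Sigma$ equal to $\log z+o(1)$ on the chosen component at $\infty$. Put
\[
 E(z)=\prod_{p\in S}(z-p)^{\Lambda_p}\prod_{i\geq2}(z-b_i)^{\Lambda_i}.
\]
Near $p$ write $E=(z-p)^{\Lambda_p}e^{\ell_p(z)}\kappa_p$, with $\ell_p$ holomorphic, $\ell_p(p)=0$ and $\kappa_p\in T$. Define
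\[
 \nu(x)=\bigl((e^{2\pi\ii\Lambda_p},\ \kappa_p^{-1}S_{p,j}(X_p)\kappa_p),\ (e^{2\pi\ii\Lambda_i})_{i\geq 2}\bigr)\in\calB .
\]

\section{Wall systems}\label{sec:walls}

In this section we extend the local Stokes data to a smooth flat connection on $\Sigma^\circ$, supported along curves of steepest descent.

A point $y\in\calB$ defines $h\colon\pi_1(\Sigma^\circ)\to T$, whose values on the loops around the finite punctures are the torus components of $y$. Let $\sigma_{p,j,\alpha}$ be the root coordinates of $\log S_{p,j}$, for $j$ in one period. A monomial $\mu$ in these coordinates has a degree $|\mu|$, a weight $\alpha(\mu)=\sum\alpha$ and an action $Z(\mu)=\sum q_\alpha(p)$, the sums being over its factors. Let $J\subset\R$ be a compact interval and $\eps>0$ a small number, and put
\[
 W_\theta=\{\,f\in\C^\times\mid|\arg(-e^{\ii\theta}f)|\leq\eps\,\}\qquad(\theta\in J).
\]
Fix a smooth function $\chi$ rising from $0$ to $1$, whose derivative has support $[-\eps/2,\eps/2]$.

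\begin{definition}
A \emph{wall system} is a finite sum $\varpi=\sum_\mu\mu\,\varpi_\mu$ over monomials whose weights are roots. Here $\varpi_\mu$ is a smooth $\frkg_{\alpha(\mu)}$-valued one-form on $\widetilde\Sigma\times J$, locally a Laurent polynomial in $h$, with $\gamma^*\varpi_\mu=\Ad(h(\gamma))^{-1}\varpi_\mu$ for deck transformations $\gamma$. We require:
\begin{enumerate}
\item[(W1)] $d-\varpi$ is flat.
\item[(W2)] Near $p\in S$ we have $\varpi=\sum_{j\in\Z}\log S_{p,j}\;d\chi_{p,j}$, where
\[
 \chi_{p,j}=\chi(k\arg(z-p)-kd_j+\theta).
\]
\item[(W3)] On the support of $\varpi_\mu$ we have $q_{\alpha(\mu)}-Z(\mu)\in W_\theta$. At the $b_i$, the form $\varpi_\mu$ and its derivatives have moderate growth.
\item[(W4)] Locally on $\widetilde\Sigma\times J$, the weights of the nonzero $\varpi_\mu$ lie in one system of positive roots.
\end{enumerate}
\end{definition}

At $b_i$ let $d_j$ be the singular directions of $Q$, and for large $R$ put
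\[
 \Delta_{i,j}(\theta)=\{\,|\zeta|>R,\ |r_i\arg\zeta-r_id_j+\theta|<2\eps\,\}.
\]
We take $\eps$ so small that these sectors are disjoint, and likewise the supports of the $d\chi_{p,j}$. The regions between them are called \emph{gaps}. For $R$ large,
\begin{equation}\label{eq:sector}
 |\arg(-e^{\ii\theta}q_\alpha)|<3\eps\quad\text{on }\Delta_{i,j}(\theta),\text{ for all $\alpha$ supporting }d_j .
\end{equation}

By (W3), near $b_i$ a wall system vanishes in the gaps and takes values in $\Lie\Sto_j$ on $\Delta_{i,j}$. So the flat frames equal to $1$ in the gaps are related by elements of the Stokes groups. By (W2) the monodromy around each $p$ with $k_p=2$ is trivial. Thus $d-\varpi$ defines a point $\Gamma(y)\in\calR$, which by (W1) does not depend on $\theta$. By (W4), parallel transport along a compact path is given by finitely many iterated integrals. Hence
\[
 \Gamma\colon\calB\to\calR
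\]
is a morphism of varieties. It is equivariant for the diagonal $T\subset\bbT$.

\begin{proposition}\label{prp:walls}
In case {\rm(a)} let $J\subset I$ be any compact interval. In case {\rm(b)} let $J$ be a sufficiently small interval around a given $\theta_0\in I$. Then wall systems exist for all small $\eps$.
\end{proposition}

\begin{proof}
\emph{Heights.} In case (a) let $\theta_0$ be the midpoint of $I$ and put
\[
 \eta_\alpha=-\re(e^{\ii\theta_0}q_\alpha)=\pm\im q_\alpha .
\]
In case (b) let $\Phi=\{\pm\alpha\}$ and $w=-e^{\ii\theta_0}q_\alpha$. As $\theta_0\notin\Theta$, distinct values $w(p)$, $p\in S$, have distinct imaginary parts. Choose $\phi\in C_c^\infty(\R)$ equal to $\re w(p)$ near $\im w(p)$ for each $p$, and put $\eta_{\pm\alpha}=\pm(\re w-\phi(\im w))$.

In both cases $\eta_\alpha$ is additive in $\alpha$, and near $p\in S$,
\begin{equation}\label{eq:height}
 \eta_\alpha=-\re\bigl(e^{\ii\theta_0}(q_\alpha-q_\alpha(p))\bigr).
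\end{equation}
The set $\{\eta_\alpha>0\}$ is the preimage under $q_\alpha$ of a simply connected domain containing none of the values $q_\alpha(p)$. So each of its components, called an \emph{$\alpha$-cell}, lies in $\Sigma^\circ$ and maps isomorphically onto this domain. The domain contains all the cones $q_\alpha(p)+W_\theta$, by the choice of $J$ and $\eps$. We will construct $\varpi_\mu$ with support in $\{\eta_{\alpha(\mu)}>0\}$, which gives (W4). It is enough to define it on one lift of each cell.

\emph{Degree one.} Let $\mu=\sigma_{p,j,\alpha}$. Near $p$ the support of $d\chi_{p,j}$ lies in one $\alpha$-cell, and there
\[
 \arg\bigl(-e^{\ii\theta}(q_\alpha-q_\alpha(p))\bigr)=k\arg(z-p)-kd_j+\theta+O(|z-p|).
\]
On this cell use a cutoff close to $p$ to interpolate between $\chi_{p,j}$ and $\chi$ applied to the left hand side. Let $\varpi_\mu$ be the differential of the resulting function times the root vector. These forms are closed and satisfy (W2) and (W3). In case (b) their brackets vanish, since $\alpha$-cells and $(-\alpha)$-cells are disjoint, and we are done.

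\emph{Higher degrees.} Assume (a), and treat the $\sigma$'s as indeterminates. We have to solve
\[
 d\varpi_\mu=\Xi_\mu\coloneqq\frac12\sum_{\mu'\mu''=\mu}[\varpi_{\mu'},\varpi_{\mu''}]
\]
by induction on the degree. The form $\Xi_\mu$ is closed by the Jacobi identity. It vanishes unless $\alpha=\alpha(\mu)$ is a root; for weight zero this is because opposite cells are disjoint. As $W_\theta$ is closed under addition, $q_\alpha-Z(\mu)\in W_\theta$ and $\eta_\alpha>0$ on its support.

The degree two brackets vanish near $S$, so $\eta_\alpha\geq c_0$ on their supports for some $c_0>0$. Suppose the same holds for $\Xi_\mu$. On an $\alpha$-cell times $J$, let $v$ be the vector field whose flow $\mathsf{f}_u$ is $(q_\alpha,\theta)\mapsto(q_\alpha-ue^{-\ii\theta},\theta)$. Put
\[
 \varpi_\mu=\int_0^\infty\mathsf{f}_{-u}^*\,\iota_v\Xi_\mu\,du ,
\]
where $\Xi_\mu$ is extended by zero to the whole $q_\alpha$-plane. Since $v\eta_\alpha=\cos(\theta-\theta_0)\geq c$, the integral has finite range. Cartan's formula gives $d\varpi_\mu=\Xi_\mu$. Each point of the support of $\varpi_\mu$ is reached from the support of $\Xi_\mu$ by flowing forward. So (W3) and the bound $\eta_\alpha\geq c_0$ pass to $\varpi_\mu$, and the bound passes to later brackets by additivity. Fix discs around $S$ on which all $|\eta_\alpha|<c_0$. All $\Xi_\mu$ and all terms of degree at least two vanish on them, which gives (W2).

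\emph{Termination.} It remains to show that only finitely many $\varpi_\mu$ are nonzero. Let $\rho_0$ be a positive smooth function on $\bbP^1\setminus\{b_i\}$ equal to $|\zeta|$ near each $b_i$. On the $\alpha$-cells,
\[
 \eta_\alpha\,|d\log\rho_0|\leq C|dq_\alpha| .
\]
Indeed, this is clear near the poles, and near a critical point of $q_\alpha$ it follows from \eqref{eq:height}. Put $\rho=\eps_1\rho_0^{\eps_2}$. For small $\eps_2>0$ the ratio $\eta_\alpha/\rho$ is non-decreasing along $v$. For small $\eps_1>0$ we have $\eta_\alpha\geq\rho$ on the supports of the degree one terms, outside the discs just fixed. By additivity and induction,
\begin{equation}\label{eq:mass}
 \eta_{\alpha(\mu)}\geq|\mu|\,\rho
\end{equation}
on the support of $\Xi_\mu$, on all forward flow lines issuing from it, and hence on the support of $\varpi_\mu$ outside those discs.

Since $Z(\mu)$ is real, $\eta_\alpha\leq|q_\alpha-Z(\mu)|$. So \eqref{eq:mass} gives
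\[
 |Z(\mu)|\leq C|\mu|\leq C\rho^{-1}|q_\alpha-Z(\mu)| .
\]
As $\rho\to\infty$ at the poles, we can choose $R$, \emph{independently of $\mu$}, with the following property. In $\{|\zeta|>R\}$ the supports and flow lines above lie in those $\Delta_{i,j}$ for which $\alpha(\mu)$ supports $d_j$.

Let $D\geq1$ bound all $\eta_\alpha/\rho$ outside the regions $\{|\zeta|>R\}$. Let $V_i$ be the leading coefficient of $Q$ at $b_i$, and $c_i=\min_{\beta\in\Phi}|\beta(V_i)|$. We claim that if the support of $\varpi_\mu$ meets $\Delta_{i,j}$, then
\[
 |\mu|\leq D\,|\alpha(\mu)(V_i)|/c_i .
\]
This is clear if $|\mu|\leq D$. Otherwise take a point of the support in $\Delta_{i,j}$ and flow backward to the support of $\Xi_\mu$. By \eqref{eq:mass} this segment stays in $\{|\zeta|>R\}$, hence in $\Delta_{i,j}$. So $\mu=\mu'\mu''$, where the supports of $\varpi_{\mu'}$ and $\varpi_{\mu''}$ meet $\Delta_{i,j}$. The function $|\beta(V_i)|$ is additive on the roots supporting $d_j$, and the claim follows by induction. By \eqref{eq:mass} every nonzero term of degree greater than $D$ meets some $\Delta_{i,j}$. Thus the degrees are bounded.
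\end{proof}

\section{Charts on the wild character variety}\label{sec:charts}

In this section we show that the local data can be recovered from the global monodromy data.

\begin{proposition}\label{prp:open}
For the wall systems constructed in Proposition~\ref{prp:walls}, the morphism $\Gamma\colon\calB\to\calR$ is an open immersion.
\end{proposition}

\begin{proof}
Both varieties are smooth and irreducible of the same dimension. By Zariski's main theorem it suffices to prove injectivity. Fix $\theta$, suppose $\Gamma(y)=\Gamma(y')$, and let $\varpi,\varpi'$ be the corresponding forms. There is a map $\varphi\colon\widetilde\Sigma\to G$ with
\[
 d\varphi=\varpi'\varphi-\varphi\varpi,\qquad\gamma^*\varphi=h'(\gamma)^{-1}\varphi\,h(\gamma).
\]
It takes values in $T$ in the gaps at the $b_i$, and equals $1$ in the base gap at $\infty$.

For $z\in\Sigma^\circ$ let $P_z\supset T$ be the parabolic subgroup with roots $\{\alpha\mid\eta_\alpha(z)\geq0\}$, and $N_z$ its unipotent radical. Put $\frkg_0=\frkt$, $\eta_0=0$, and
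\[
 \deg_z(g)=\max\{\,\eta_\alpha(z)-\eta_\beta(z)\mid\text{the block $\frkg_\alpha\to\frkg_\beta$ of $\Ad g$ is nonzero}\,\}.
\]
This is non-negative because $\Ad g$ is not nilpotent. It vanishes exactly on $P_z$, and it is invariant under left and right multiplication by $P_z$. In particular $f(z)=\deg_z\varphi(z)$ is a function on $\Sigma^\circ$.

Near a point $z_0$ the forms $\varpi,\varpi'$ take values in $\Lie N_{z_0}$, and $N_{z_0}\subset N_z$. So
\begin{equation}\label{eq:local}
 \varphi(z)\in N_{z_0}\varphi(z_0)N_{z_0},
\end{equation}
and $f(z)=\deg_z\varphi(z_0)$ near $z_0$. This is a maximum of finitely many harmonic functions. (In case (b) we use the complex structure on $\Sigma^\circ$ for which $\eta_\alpha+\ii\im w$ is holomorphic.) Thus $f$ is continuous and subharmonic. By \eqref{eq:height} it tends to $0$ at $S$. Near $b_i$ it vanishes, because $\varphi\in T$ in the gaps, and $\varphi\in T\Sto_j\subset P_z$ on $\Delta_{i,j}$ by \eqref{eq:sector}. By the maximum principle $f=0$.

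Hence $\varphi(z_0)\in P_z$ for all $z$ near $z_0$. If $\eta_\alpha(z_0)=0$, then $\eta_\alpha$ takes both signs near $z_0$. So the intersection of these $P_z$ is $TN_{z_0}$. By \eqref{eq:local} the $T$-component of $\varphi(z)\in TN_z$ is constant, and therefore equal to $1$. We conclude that $h=h'$ and that $\varphi(z)\in N_z$ for all $z$.

Now work near $p\in S$, where $\varpi$ and $\varpi'$ take values in $\Lie L_p$. We claim that $\varphi\in L_p$ there. We may assume $k=2$. Along a generic ray from $p$, the signs of the $\eta_\beta$ for roots $\beta$ not in $L_p$ are eventually those of their linear terms. So $N_z$ lies in a parabolic subgroup with Levi factor $L_p$, and then $\varphi$ lies in this parabolic subgroup on the whole punctured disc. The opposite ray gives the opposite parabolic subgroup, which proves the claim.

Let $\varphi_j\in L_p$ be the constant value of $\varphi$ in the $j$-th gap at $p$. By (W2), $\varphi_j=S'_{p,j}\varphi_{j-1}S_{p,j}^{-1}$. On a generic ray $\arg(z-p)=\vartheta$ we have $N_z\cap L_p=N(\vartheta+\theta_0/k)$ for $z$ near $p$, and this group contains $\Sto_j$ on the support of $d\chi_{p,j}$. So Lemma~\ref{lmm:rigid} applies with $\kappa=(\theta_0-\theta)/k$. It gives $\varphi_j=1$, whence $S'_{p,j}=S_{p,j}$ and $y=y'$.
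\end{proof}

\section{Sectorial normalization}\label{sec:analytic}

In this section we turn a wall system into a normalization. Only (W1)--(W4) are used.

\begin{proposition}\label{prp:analytic}
Let $\varpi$ be a wall system with $|J|>8\eps$. There is a normalization $H$ on the interior of $J+[-\pi/2+4\eps,\pi/2-4\eps]$ such that
\begin{equation}\label{eq:RH}
 \RH_t\circ H=\Gamma\circ\nu\circ c_t .
\end{equation}
At the same value of $\tau$, the normalizations given by two wall systems differ by $O(e^{-c|t|})$.
\end{proposition}

\begin{proof}
Let $x$ vary in a compact set. Choose $\theta\in J$ with $|\arg t-\theta|\leq\pi/2-4\eps$, and evaluate $\varpi$ at $\theta$ and $y=\nu(c_t(x))$.

\emph{The outer connection.} The form
\[
 \calA=t\,dQ+dE\,E^{-1}+\Ad(Ee^{tQ})\varpi
\]
is single-valued on $\Sigma^\circ$, and $d-\calA$ is flat. We have $\mu(y)=O(|t|^C)e^{-tZ(\mu)}$. So the $\mu$-th term of $\Ad(Ee^{tQ})\varpi$ is $e^{t(q_{\alpha(\mu)}-Z(\mu))}$ times a form of moderate growth in $t$ and $z$. By (W3), outside any fixed neighbourhood of $S$ this term is $O(e^{-c|t|})$ with all its derivatives, and it vanishes to infinite order at the $b_i$.

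\emph{The inner connections.} Take $\delta>0$ small. On the punctured disc of radius $\delta$ at $p$ put $\zeta=t^{1/k}(z-p)$ and
\[
 \calY_j(z)=e^{\ell_p(z)+tQ_p^c(z)}\,Y_j(\zeta;V_p(z),X_p)\,u_p^{-1},\qquad u_p=\kappa_p^{-1}t^{\Lambda_p/k}e^{-tQ(p)} .
\]
Since $Q^c_p$ is central in $\Lie L_p$,
\[
 \calY_j=\widetilde F_j\,Ee^{tQ},\qquad\widetilde F_j=e^{\ell_p}F_j(\zeta;V_p(z),X_p)e^{-\ell_p}.
\]
The form $\calA_p=d\calY_j\,\calY_j^{-1}$ does not depend on $j$. If $k=1$, it has a simple pole with residue $X_p$. If $k=2$, it is holomorphic and
\begin{equation}\label{eq:value}
 (\calA_p/dz)(p)=tQ'(p)+\tau X_p+O(1).
\end{equation}
The ratios $\calY_j^{-1}\calY_{j-1}=u_pS_{p,j}(X_p)u_p^{-1}$ are the Stokes factors of $y$. Let $\calY_j'$ be the flat frame of $d-\calA$ equal to $Ee^{tQ}$ in the $j$-th gap. By (W2) these frames have the same ratios. Hence $\Psi_p=\calY_j(\calY_j')^{-1}$ is single-valued and transforms $\calA$ into $\calA_p$.

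On the annulus $\delta/2\leq|z-p|\leq\delta$, the map $\Psi_p$ equals $\widetilde F_j$ in the $j$-th gap, and is exponentially close to it on the two adjacent walls. There $\arg\zeta$ lies in a closed subinterval of \eqref{eq:super}. So $\Psi_p=1+O(\tau^{-1})$ on the annulus, with all derivatives.

\emph{Gluing.} Let $\psi$ be a radial cutoff equal to $1$ near $|z-p|=\delta/2$ and to $0$ near $|z-p|=\delta$. Define $\calA^\sharp$ to be $\calA_p$ for $|z-p|\leq\delta/2$, the gauge transform of $\calA$ by $\exp(\psi\log\Psi_p)$ on the annulus, and $\calA$ elsewhere. It is flat. Its $(0,1)$-part $a$ is smooth on $\bbP^1$, is $O(\tau^{-1})$ with all derivatives, vanishes near $S$, and vanishes to infinite order at the $b_i$.

The operator $\bar\partial$ is an isomorphism from $\frkg$-valued functions of class $C^{1,1/2}$ vanishing at $\infty$ to $(0,1)$-forms of class $C^{0,1/2}$. By the implicit function theorem there is a unique $g\colon\bbP^1\to G$ near $1$ with
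\[
 g^{-1}\bar\partial g=-a,\qquad g(\infty)=1 .
\]
It satisfies $g=1+O(\tau^{-1})$ in $C^{1,1/2}$ and depends holomorphically on $a$, hence on $(t,x)$. It is smooth, holomorphic near $S$, and has holomorphic Taylor series at the $b_i$. Therefore
\[
 A=\Ad(g)\calA^\sharp+dg\,g^{-1}
\]
is flat and of type $(1,0)$, and it lies in $\calM(t)$ with exponents $\Lambda_i$.

On a circle outside the discs $A=t\,dQ+O(\tau)$, so $A/t$ is near $dQ$. If $k_p=1$, then $\res_pA=\Ad(g(p))X_p$. If $k_p=2$, we use \eqref{eq:value} and the fact that $[\frkg,Q'(p)]$ has no $\frkm_p$-component. In both cases we get
\[
 H(t,x)\coloneqq x(A)=x+O(\tau^{-1}).
\]

\emph{Monodromy data.} The local system of $d-A$ is that of $d-\varpi$. At $b_i$ let $Y_j'$ be the solution equal to $gEe^{tQ}$ in the $j$-th gap. On each of the two adjacent sectors $\Delta$ it is $gEe^{tQ}$ times a function of moderate growth with values in the corresponding Stokes group. By \eqref{eq:sector} it is therefore asymptotic to the formal solution on the gap and on both sectors. Let $Y_j$ be the canonical solutions for the same formal solution. Then $\varphi_j=Y_j^{-1}Y_j'$ satisfies the hypotheses of Lemma~\ref{lmm:rigid} for $tQ$, with $\kappa=(\arg t-\theta)/r_i$. So $Y'_j=Y_j$, which proves \eqref{eq:RH}.

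For generic $x$ the residues of $A$ are non-resonant, so $\RH_t$ is locally injective at $A$. Then \eqref{eq:RH} shows that $H$, which is continuous in $\theta$, does not depend on $\theta$. It also shows that $H$ sends solutions of \eqref{eq:normal} to solutions of the isomonodromy equation. By continuity both statements hold for all $x$. By Lemma~\ref{lmm:unique}, whose proof is local at $x=0$, the map $H$ does not depend on $\delta$ or $\psi$.

\emph{Comparison.} For two wall systems use the same $\delta$ and $\psi$. The forms $\calA_p$ coincide, as they depend on $t$ only through $\tau$. Both outer connections are exponentially close to $t\,dQ+dE\,E^{-1}$. At a point of the annulus the two maps $\Psi_p$ are exponentially close to $\widetilde F_j$ and $\widetilde F_l$, where $\arg\zeta$ lies in closed subsectors of both sectors \eqref{eq:super}. There $\widetilde F_j^{-1}\widetilde F_l$ is a product of conjugated Stokes factors, each exponentially close to $1$. So the two forms $\calA^\sharp$ differ by $O(e^{-c|t|})$ with all derivatives, and so do the two maps $H$.
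\end{proof}

\section{Poisson structures and proofs of the main theorems}\label{sec:poisson}

In this section we compare the symplectic forms in the different charts, using the Atiyah--Bott integral in the manner of \cite{Boa01}.

By \eqref{eq:RH} the map $\nu$ is generically a local isomorphism. Consider the smooth part of a generic subvariety of $\calP$ on which $\Lambda_1,\dots,\Lambda_m$ and the adjoint orbits of the $X_{a_k}$ are fixed. It is preserved by $\bbT$ and $c_t$, and $\Gamma\circ\nu$ maps it to the corresponding leaf of $\MB$. Let $\Omega$ be the pullback of the symplectic form.

\begin{proposition}\label{prp:poisson}
The form $\Omega$ is $\bbT$-invariant. It is the same for two wall systems whose sectors in Proposition~\ref{prp:analytic} overlap.
\end{proposition}

\begin{proof}
By \eqref{eq:RH}, $c_t^*\Omega$ is a constant multiple of $H^*\omega$. Take two tangent vectors $\partial_1,\partial_2$. Put $\xi_l=\partial_lg\,g^{-1}$ and $\nabla\xi=d\xi-[A,\xi]$. The one-forms
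\[
 \beta_l=\Ad(g)\,\partial_l\calA^\sharp=\partial_lA-\nabla\xi_l
\]
and $\partial_lA$ are $\nabla$-closed, so away from the poles
\[
 (\partial_1\calA^\sharp,\partial_2\calA^\sharp)=(\beta_1,\beta_2)=d\bigl((\partial_1A,\xi_2)-(\xi_1,\beta_2)\bigr).
\]
We apply Stokes' theorem. At $b_i$ the forms $\beta_l$ are smooth, and $\partial_lA$ has the same principal part as $[\xi_l,A]$. The residue there is $-\res_{b_i}(A,[\xi_1,\xi_2])$. At $a_k$ let $X=\res_{a_k}A$, and write $\Ad(g(a_k))\partial_lX_{a_k}=[\xi_l',X]$. The residue there is
\[
 -(X,[\xi_1+\xi_1',\xi_2+\xi_2'])+(X,[\xi_1',\xi_2']).
\]
Thus $H^*\omega(\partial_1,\partial_2)$ is the sum of the Kirillov--Kostant forms of the $X_{a_k}$ and a universal multiple of
\begin{equation}\label{eq:AB}
 \int_{\bbP^1}(\partial_1\calA^\sharp,\partial_2\calA^\sharp).
\end{equation}

Outside the discs around $S$ the integrand vanishes. Indeed, the $\frkt$-components have type $(1,0)$, and by (W4) opposite roots never occur at the same point. On the disc at $p$ the form $\calA^\sharp$ depends on $x$ only through $X_p$ and the exponents. So $\bbT$ acts on it by constant conjugations. Hence $H^*\omega$ is $\bbT$-invariant, and so is $\Omega$, since $c_t$ commutes with $\bbT$.

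For two wall systems, \eqref{eq:AB} and the last step of the previous proof give $c_t^*(\Omega-\Omega')=O(e^{-c|t|})$. Fix $x$ and compose $c_t$ with the constant element $(t^{-\Lambda_p/k_p}e^{tQ(p)})$ of $\bbT$, with the $\Lambda_p$ evaluated at $x$. The composite fixes $x$. Its differential there is $1+(\log t)N$ with $N^2=0$, because the $\Lambda_p$ are $\bbT$-invariant. So $(\Omega-\Omega')_x=O(e^{-c|t|}|\log t|^2)$. The left hand side does not depend on $t$, and is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prp:walls} and~\ref{prp:analytic}, each $\theta\in I$ has a normalization on a neighbourhood of $[\theta-\pi/2,\theta+\pi/2]$. By Lemma~\ref{lmm:unique} these patch to a unique $H_I$. Finitely many of them cover a punctured neighbourhood of $\tau=\infty$, and their differences are $O(e^{-c|\tau|^2})$. The Ramis--Sibuya theorem \cite{LR} states that bounded holomorphic functions with this property have a common asymptotic expansion in $\tau^{-1}$, of Gevrey order $1/2$. Our sectors have opening greater than $\pi/2$ in $\tau$, so the $H_I$ are the Borel sums of this expansion. This proves (1).

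The image of $\nu$ is Zariski dense, so by \eqref{eq:RH} the morphism $\Gamma$ depends only on $I$. Now (2) follows from Proposition~\ref{prp:open}.

The formulas in (3) follow from (2). They define $T$-equivariant birational maps of $\calR$. The weights of $T$ on the tangent space of $\calR$ at the trivial data occur in opposite pairs. Hence the weights of $\C[\calR]$ form a group, and $\C(\calR)^T=\C(\MB)$. So these maps descend to $\MB$. They preserve the formal monodromies at the $b_i$ and the conjugacy classes at the $a_k$. By Proposition~\ref{prp:poisson} they preserve the symplectic forms of the generic leaves, so they are Poisson.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Take wall systems for $(Q^0,a^0)$ over the intervals
\[
 J=[n\pi+\eps_0/2,(n+1)\pi-\eps_0/2],
\]
with $\eps<\eps_0/16$ small. Their construction is $2\pi$-periodic in $\theta$ up to relabelling the local Stokes factors, so only finitely many supports occur.

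For $(Q,a)$ near $(Q^0,a^0)$, the points of $S$ move slightly and the groups $L_p$ do not change. Identify the varieties $\calB$ and $\calR$ with those of $(Q^0,a^0)$ as in Remark~\ref{rmk:perturb}. Choose a diffeomorphism $\phi$ of $\bbP^1$, close to the identity, that takes the new punctures to the old ones. We take it to be a translation near each finite puncture and the identity near $\infty$. On the support of $\phi^*\varpi_\mu$ the ratio
\[
 \frac{q_{\alpha(\mu)}-Z(\mu)}{(q^0_{\alpha(\mu)}-Z^0(\mu))\circ\phi}
\]
is uniformly close to $1$. Near $S$ this holds because only degree one terms occur, and numerator and denominator vanish to the same order. Near the $b_i$ they have poles of the same order, and elsewhere we use compactness.

Since there are finitely many terms, $\phi^*\varpi$ satisfies (W1)--(W4) for $(Q,a)$, with $2\eps$ in (W3) and with the old singular directions. It defines the same open immersion $\Gamma$. By Remark~\ref{rmk:perturb}, the proofs of Propositions~\ref{prp:analytic} and~\ref{prp:poisson} apply to it, and we conclude as above. The existence statement is Proposition~\ref{prp:exist}.
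\end{proof}

\begin{corollary}\label{crl:connection}
Assume {\rm(a)}. Let $x^0=((X^0_p),(\Lambda_i))\in\calP$ satisfy $|\re\alpha(\Lambda_p)|<1/8$ for all $\alpha$ and $p$. There is a solution of the isomonodromy equation with monodromy data $\Gamma_I(\nu(x^0))$ such that
\[
 X_p(t)=\Ad(e^{tQ(p)}t^{-\Lambda_p/k_p})X^0_p+O(|t|^{-1/4})
\]
as $t\to\infty$ on the ray bisecting $I$. In particular, if the same solution arises on the ray bisecting $I'$ with constants $x^1$, then $\nu(x^1)=\Gamma_{I'}^{-1}\Gamma_I(\nu(x^0))$.
\end{corollary}

\begin{proof}
On this ray, $x=c_t^{-1}(x^0)$ is the translate of $x^0$ by an element of $\bbT$ on which all roots are $O(|t|^{1/8})$. The construction of $\Psi_p$ is $T$-equivariant. So the proof of Proposition~\ref{prp:analytic} applies to $x$, with $\Psi_p-1$ and $g-1$ of order $|t|^{-3/8}$ and an error $O(|t|^{1/8})$ in \eqref{eq:value}. The outer terms remain exponentially small. This gives $x(A)=x+O(|t|^{-1/4})$.
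\end{proof}

\section{Unfolding and the exponential torus}\label{sec:unfolding}

In this section we take $Q=Vz$ with $V\in\frkt_\R$ regular, and real points $a_1<\dots<a_s$. This is the system of Jimbo, Miwa, M\^ori and Sato \cite{JMMS}. Let $U^\pm$ correspond to the roots with $\pm\alpha(V)>0$. Label the singular directions by $d_j=j\pi$, and choose all lifts and paths through the upper half plane. The local data at $a_k$ amount to the element
\[
 m_k=v_kh_ku_k\in U^-TU^+,\qquad v_k=S_{a_k,0},\quad u_k=S_{a_k,1}.
\]
If $M_k$ is the monodromy around $a_k$ of the canonical solution $Y_0$ at $\infty$, then
\[
 \calB=(U^-TU^+)^s,\qquad\calR=\{\,(M_k)\in G^s\mid M_s\cdots M_1\in U^-TU^+\,\}.
\]

\begin{proposition}
The charts $\Gamma_+$ for $I=(0,\pi)$ and $\Gamma_-$ for $I=(-\pi,0)$ are
\begin{align*}
 \Gamma_+&\colon\ M_k=(u_{k+1}\cdots u_s)^{-1}\,m_k\,(u_{k+1}\cdots u_s),\\
 \Gamma_-&\colon\ M_k=(v_1\cdots v_{k-1})\,m_k\,(v_1\cdots v_{k-1})^{-1}.
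\end{align*}
\end{proposition}

\begin{proof}
The form $\varpi$ vanishes near the real axis in $\Sigma^\circ$. Let $Y^{(k)}$ be the flat frame on the upper half plane equal to $1$ along $(a_k,a_{k+1})$, where $a_0=-\infty$ and $a_{s+1}=+\infty$.

For $\theta\in(0,\pi)$ the gap with label $0$ contains the positive real direction. So $Y_0=Y^{(s)}$, $Y^{(k)}=Y^{(k-1)}u_k$, and $Y^{(k)}$ has monodromy $m_k$ around $a_k$. For $\theta\in(-\pi,0)$ this gap contains the negative real direction. So $Y_0=Y^{(0)}$, $Y^{(k)}=Y^{(k-1)}v_k$, and $Y^{(k-1)}$ has monodromy $m_k$.
\end{proof}

For $s\geq2$ and non-abelian $G$ the two charts differ, so the formal normalization diverges. For $s=2$ the map $\Gamma_-^{-1}\Gamma_+$ is a refactorization map of the kind studied in \cite{WX}.

Fix the formal monodromy at $\infty$, and write $M_s\cdots M_1=bw$ with $b\in U^-T$, $w\in U^+$. For $\varkappa\in T$ put $M_+=w^{-1}\varkappa$ and $M_-=\varkappa^{-1}b^{-1}$, so that
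\[
 M_-M_s\cdots M_1M_+=1 .
\]
Let $\Upsilon_\varkappa$ send $(M_k)$ to the conjugacy class of this tuple. Up to exchanging $U^\pm$ and relabelling the parameter, this is the unfolding map of \cite[\S6]{HY}. For generic $\varkappa$ it embeds the wild monodromy data, modulo $T$, as an open subset of the tame ones, modulo $G$. Let $\mathsf{D}_k$, $1\leq k<s$, be the Dehn twist that conjugates $M_k,\dots,M_1,M_+$ by the inverse of their product. Put $\mathsf{D}_k(\varkappa)=\Upsilon_\varkappa^{-1}\mathsf{D}_k\Upsilon_\varkappa$.

\begin{proposition}\label{prp:dehn}
We have
\[
 \mathsf{D}_k(\varkappa')^{-1}\,\mathsf{D}_k(\varkappa)=\Gamma_+\circ(\underbrace{1,\dots,1}_{k},\varkappa/\varkappa',\dots,\varkappa/\varkappa')\circ\Gamma_+^{-1}.
\]
These elements generate the action of the exponential torus. For $s=2$,
\[
 \mathsf{D}_1(\varkappa)\,\Gamma_+(m_1,m_2)=\Gamma_-(m_1,\Ad(h_1\varkappa)m_2).
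\]
\end{proposition}

\begin{proof}
Let $(M_j)=\Gamma_+(m)$. Put $w_k=u_{k+1}\cdots u_s$ and $b'=v_kh_k\cdots v_1h_1$. Then $w=w_0$ and $M_k\cdots M_1M_+=w_k^{-1}b'\varkappa$. Apply $\mathsf{D}_k$, and then conjugate the whole tuple by $b'\varkappa$. The net effect is to conjugate $M_k,\dots,M_1,M_+$ by $w_k$ and the other entries by $b'\varkappa$. The new $M_+$ lies in $U^+\varkappa$ and the new $M_-$ in $U^-T$. So the result is $\Upsilon_\varkappa(M')$, where
\[
 M_j'=\Ad(u_{j+1}\cdots u_k)^{-1}m_j\quad(j\leq k),\qquad M_j'=\Ad(b'\varkappa)M_j\quad(j>k).
\]
Both $b'$ and the $M'_j$ with $j\leq k$ depend only on $m_1,\dots,m_k$. For $j>k$, the element $M_j$ depends only on $m_{k+1},\dots,m_s$, and does so $T$-equivariantly. Both formulas follow. The displayed elements and the diagonal $T$, which acts trivially on $\MB$, generate $\bbT$.
\end{proof}

Thus for $s=2$ the unfolded Dehn twist is the nonlinear Stokes map composed with an element of the exponential torus depending on $h_1$. For $\mathrm{SL}_2$ this decomposition is due to Klime\v{s} \cite{Kli}.

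\appendix

\section{Existence of real times}

\begin{proposition}\label{prp:exist}
For all $G$, $s$ and $r_1,\dots,r_m$ there is $(Q^0,a^0)$ as in Theorem~\ref{thm:open}.
\end{proposition}

\begin{proof}
We first construct a real rational function $q$ with poles of orders $r_i$ on $\R\bbP^1$, whose other critical points are all real and non-degenerate. Start with such a polynomial of degree $r_1$. To add a pole of order $r$, take distinct nonzero real numbers $e_0,\dots,e_r$ with sum zero. There is a polynomial $P$ of degree $r$ in $\zeta^{-1}$ with
\[
 1+P'(\zeta)=\zeta^{-r-1}\prod_{j=0}^r(\zeta-e_j).
\]
Take a real point $b$ with $q'(b)\neq0,\infty$, and add $\delta\,q'(b)P((z-b)/\delta)$ to $q$. For small $\delta>0$ the old critical points persist, and $r+1$ new real non-degenerate ones appear near the points $b+\delta e_j$. This accounts for all of them.

Now put $Q^0=Vq+V'z$, with $V\in\frkt_\R$ regular and $V'\in\frkt_\R$ small and generic. The critical points of $q^0_\alpha$ are the solutions of $q'(z)=-\alpha(V')/\alpha(V)$. They are real and non-degenerate, and they are distinct for non-proportional roots. Take the $a^0_k$ real and generic.
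\end{proof}

\end{document}
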